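\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{{\rm d}}
\newcommand{\TV}{{\rm TV}}

\begin{document}

\title[Decay of Total Variation for Large $L^\infty$ Data]
{Decay of Total Variation and Disappearance of Vacuum for Isothermal and Nearly Isothermal Gas Dynamics with Large $L^\infty$ Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Glimm--Lax theorem for large data in gas dynamics.
For the isothermal Euler equations, all initial data in a bounded invariant region, with or without vacuum, generate a global entropy solution in which interior vacuum disappears instantly. At each positive time, the velocity and the logarithm of the density have locally bounded variation in the interval occupied by the gas, with a universal scale-invariant estimate.
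For the isentropic equations with bounded data away from the vacuum, we construct global entropy solutions with a uniform positive lower bound on the density and with total variation decaying like $1/t$, provided that $\gamma-1$ is small in terms of the amplitude of the data alone.
The initial variation may be infinite, and the bounds persist in the isothermal limit $\gamma\to1$.
The proof combines a space-time estimate for the spreading of rarefaction waves with a Harnack-type inequality for the time-averaged pressure.
\end{abstract}

\maketitle

\section{Introduction}

This paper studies the regularity of entropy solutions of the Euler equations for barotropic gas dynamics when the initial data are large, merely bounded, and allowed to contain the vacuum. In one space dimension, the equations read
\begin{equation}\label{euler}
\begin{cases}
\partial_t\rho+\partial_x m=0,\\[1mm]
\partial_t m+\partial_x\big(\frac{m^2}{\rho}+p\big)=0,
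\end{cases}
\end{equation}
with density $\rho\ge0$, momentum $m=\rho u$, and pressure
\begin{equation}\label{pressure}
p=\frac{\rho^\gamma}{\gamma},\qquad \gamma=1+2\theta\ge1.
\end{equation}
The gas is isothermal for $\theta=0$ and isentropic for $\theta>0$. We prescribe
\begin{equation}\label{data}
(\rho,m)|_{t=0}=(\rho_0,m_0)(x).
\end{equation}

\smallskip
There are two existence theories for large data. The first uses Glimm's method \cite{Glimm} and requires data of bounded variation away from the vacuum. Nishida \cite{Nishida} treated $\gamma=1$ by showing that the total variation of $\ln\rho$ does not increase. Nishida--Smoller \cite{NS} treated $\gamma>1$ when the product of $\gamma-1$ and the initial total variation is small. See Asakura \cite{Asakura} for the decay of isothermal solutions with $BV$ data, and Frid \cite{Frid} for periodic $BV$ data.

\smallskip
The second theory uses compensated compactness and allows $L^\infty$ data with vacuum. It is due to DiPerna \cite{DiPerna}, Ding-Chen-Luo \cite{DCL}, Lions-Perthame-Tadmor \cite{LPT}, and Lions-Perthame-Souganidis \cite{LPS} for $\gamma>1$, and to Huang-Wang \cite{HW} for $\gamma=1$; see also \cite{LS}. In this setting, Chen-Huang-Wang \cite{CHW} proved that isentropic solutions converge along a subsequence to an isothermal solution as $\gamma\to1$. They also showed that the vacuum between the two rarefaction waves of a Riemann solution disappears in this limit. Compensated compactness gives neither a bound on the variation nor a lower bound on the density.

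\smallskip
For data of \emph{small} oscillation, the two settings are linked by the theorem of Glimm-Lax \cite{GL}: bounded data generate a solution whose variation on an interval $I$ is at most $C(1+|I|/t)$. See Bianchini-Colombo-Monti \cite{BCM} for a front tracking proof, and \cite{BMV,CFK} for recent uniqueness results. For large data, this smoothing is known for convex scalar laws and for genuinely nonlinear Temple systems \cite{BG}. The results on \eqref{euler} that we know of are weaker. They include fractional regularity for $\gamma=3$ \cite{LPT,AMT}, strong traces away from the vacuum \cite{Talamini}, decay of periodic solutions without a rate \cite{CF}, and time-dependent lower bounds on the density of classical solutions \cite{GChen}. Bressan-Chen-Zhang \cite{BCZ} constructed front tracking approximations of the $p$-system whose variation blows up in finite time.

\smallskip
Our aim is to remove the smallness of the oscillation from the Glimm--Lax theorem for isothermal and nearly isothermal gases. For $\gamma=1$, we show that all data in the class of \cite{HW,CHW} generate an entropy solution that becomes locally $BV$ and loses its interior vacuum at once (Theorem \ref{main1}). For $\gamma>1$ and data away from the vacuum, we replace the Nishida--Smoller condition by a condition on $\gamma-1$ and the amplitude alone, and obtain $BV$ bounds and a positive lower bound on the density that are uniform in the isothermal limit (Theorem \ref{main2}). These are existence theorems with estimates. We do not prove uniqueness, nor that every $L^\infty$ entropy solution satisfies the estimates.

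\smallskip
For $\gamma=1$, the main step is a local inequality of the form
\begin{equation}\label{idea}
\TV(\ln\rho(t))\le C_T\big(1+\TV(\ln\rho(t-T))\big)^{1/2},
\end{equation}
whose constant does not depend on a lower bound for the density. It has two ingredients. First, the time integral of $\TV(\sqrt\rho)$ is controlled by the square root of Nishida's functional. This rests on the balance between spreading and cancellation, as in \cite{GL}, with distances measured by the weight from Lax's Riccati equation \cite{Lax}. When $\gamma=1$, this weighted distance is conserved exactly across transversal shocks of any strength. Second, the time average of the pressure on \emph{every} fluid particle has a positive lower bound. Hence every wave that survives for a time $T$ contributes a definite amount to that time integral, even if it moves close to the vacuum. Iterating \eqref{idea} removes all dependence on the initial variation.

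\smallskip
The main theorems are stated in \S 2. In \S 3, we construct front tracking approximations in which the number of reflections is independent of the size of the rarefaction fronts. The space-time estimate is proved in \S 4. The pressure bound and \eqref{idea} are proved in \S 5, and the main theorems in \S 6. In \S 7, we draw consequences for vacuum states and periodic solutions.

\section{Entropy Solutions and the Main Theorems}

Set
$$
r(\rho)=\frac{\rho^\theta-1}{\theta}\quad\mbox{for $\theta>0$},\qquad r(\rho)=\ln\rho\quad\mbox{for $\theta=0$}.
$$
The Riemann invariants are $r\pm u$, and $r\ge\ln\rho$. For $w_0\in\R$, let $\Sigma^{(\theta)}(w_0)$ be the closure of
$\{(\rho,\rho u):\rho>0,\ |u|+r(\rho)\le w_0\}$.
These compact sets are the invariant regions used in \cite{HW,CHW}.

\begin{definition}\label{def}
A measurable function $(\rho,m)$ on $\R_+^2=[0,\infty)\times\R$ with values in some $\Sigma^{(\theta)}(w_0)$ is an entropy solution of \eqref{euler}--\eqref{data} if
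$$
\int_{\R_+^2}\big(\eta\,\partial_t\phi+q\,\partial_x\phi\big)\,\dd x\dd t+\int_\R\eta(\rho_0,m_0)\phi(0,x)\,\dd x\ge0
$$
for every nonnegative $\phi\in C_0^\infty(\R^2)$ and every entropy pair $(\eta,q)$ that is continuous on $\Sigma^{(\theta)}(w_0)$ and smooth, with $\eta$ convex, on $\{\rho>0\}$.
\end{definition}

The entropies $\pm\rho$, $\pm m$, and the mechanical energy are included. We always use the representative that is weakly continuous in $t$.

For $\rho_*>0$, the system is invariant under
\begin{equation}\label{scaling}
(\rho,u,x)\mapsto(\rho/\rho_*,\,u/\rho_*^\theta,\,x/\rho_*^\theta).
\end{equation}
If $r(\rho_*)=w_0$, this maps $\Sigma^{(\theta)}(w_0)$ onto $\Sigma^{(\theta)}(0)$. We may therefore take $w_0=0$.

\subsection{Isothermal case}

\begin{theorem}[Main Theorem for $\theta=0$]\label{main1}
There is an absolute constant $C$ with the following property. For any measurable data with values in $\Sigma^{(0)}(0)$, problem \eqref{euler}--\eqref{data} with $\theta=0$ has an entropy solution with values in $\Sigma^{(0)}(0)$ such that, whenever $0<\mu\le t$, $x_1<x_2<x_3<x_4$, and
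\begin{equation}\label{mass}
\int_{x_1}^{x_2}\rho(t,x)\,\dd x\ge\mu,\qquad \int_{x_3}^{x_4}\rho(t,x)\,\dd x\ge\mu,
\end{equation}
the following estimate holds on $I=(x_2,x_3)${\rm :}
\begin{equation}\label{universal}
\|\ln\rho(t)\|_{L^\infty(I)}+\TV(\ln\rho(t);I)+\TV(u(t);I)\le\exp\Big(C\,\frac{(x_4-x_1)^2}{\mu^2}\Big).
\end{equation}
If the data are periodic, the solution can be chosen with the same period.
\end{theorem}

The estimate requires only some mass on each side of $I$. Remark \ref{example} shows why both sides appear. We do not claim that the right side of \eqref{universal} is optimal.

\subsection{Isentropic case}

\begin{theorem}[Main Theorem for small $\theta\ge0$]\label{main2}
For every $A>0$, there exist $\theta_A>0$ and $C_A$ such that the following holds. If $0\le\theta\le\theta_A$ and the measurable data satisfy
\begin{equation}\label{amplitude}
|u_0|+|\ln\rho_0|\le A\qquad\mbox{a.e.},
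\end{equation}
then \eqref{euler}--\eqref{data} has an entropy solution $(\rho^{(\theta)},m^{(\theta)})$ with
\begin{equation}\label{GLbound}
|u^{(\theta)}|+|\ln\rho^{(\theta)}|\le C_A,\qquad
\TV\big((\rho^{(\theta)},u^{(\theta)})(t);I\big)\le C_A\Big(1+\frac{|I|}{t}\Big)
\end{equation}
for all $t>0$ and all intervals $I$. It can be chosen with the same period as the data if these are periodic.
For fixed data, every sequence $\theta\to0$ has a subsequence along which these solutions converge in $L^1_{\rm loc}(\R)$, for every $t\ge0$, to an isothermal entropy solution satisfying \eqref{GLbound}.
\end{theorem}

A restriction on $\theta$ is to be expected: the Riemann solution with $\rho_0=1$ and $u_0=A\,{\rm sign}\,x$ contains a vacuum as soon as $\theta A\ge1$.

\subsection{Lagrangian coordinates}
With the mass coordinate $y$ and $v=1/\rho$, system \eqref{euler} becomes
\begin{equation}\label{lagr}
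\partial_tv-\partial_yu=0,\qquad\partial_tu+\partial_yp=0.
\end{equation}
For bounded solutions with density bounded below, this change of variables preserves weak solutions and convex entropy inequalities \cite{Wagner}. The characteristic speeds are $\mp c$ with $c=\rho^{1+\theta}$, and $\dd p/\dd r=c$, $\dd v/\dd r=-1/c$. In $\Sigma^{(\theta)}(0)$,
\begin{equation}\label{region}
c\le\rho\le1,\qquad p\le\rho,\qquad |u|\le-r\le\ln v.
\end{equation}

\section{Construction of Approximate Solutions}

Throughout, $C$ denotes an absolute constant. The constants $K$ and $\theta_*>0$ depend only on the bounds $M$ and $N$ in the statement at hand. For $\theta=0$, the restriction $\theta\le\theta_*$ is void, so $M$ and $N$ may then be arbitrarily large.

\subsection{Wave curves}
The 1-waves move to the left and the 2-waves to the right. Subscripts $a$ and $b$ denote the states ahead of and behind a wave. An $i$-wave of strength $\sigma$ satisfies
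$$
r_b-r_a=\sigma,\qquad u_b-u_a=(-1)^i\big(\sigma+h(r_a,\sigma)\big).
$$
For a rarefaction wave, $\sigma<0$ and $h=0$. For a shock, $\sigma>0$ and
$\sigma+h=\sqrt{(p_b-p_a)(v_a-v_b)}$.
The inequality of arithmetic and geometric means gives $\partial_\sigma h\ge0$, so that $h\ge0$. For $\sigma>0$, $h$ is $\sigma^3$ times a smooth function of $(\theta,r_a,\sigma)$. When $\theta=0$, $h=2\sinh(\sigma/2)-\sigma$.

Fix parameters $0<\nu<\kappa<\frac12$. As in \cite{BC}, we replace very weak shocks by jumps along the rarefaction curves. Let $\beta$ be smooth and nondecreasing, with $\beta=0$ on $(-\infty,3]$ and $\beta=1$ on $[4,\infty)$, and set
$$
S(r,\sigma)=\sigma+\beta(\sigma/\kappa)\,h(r,\sigma).
$$
Then $\partial_\sigma S\ge1$. On bounded sets of $(r,\sigma)$ and for small $\theta$, the derivatives of $S$ in $(\theta,r,\sigma)$ up to third order are bounded independently of $\kappa$. The Riemann problem with left and right states $U_-$ and $U_+$ is solved by the unique pair of strengths with
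\begin{equation}\label{riemann}
r_-+\sigma_1=r_++\sigma_2,\qquad S(r_-,\sigma_1)+S(r_+,\sigma_2)=u_--u_+.
\end{equation}
For bounded states and small $\theta$, the middle state is not a vacuum. We measure the jump by Nishida's quantity \cite{Nishida}:
$$
d(U_-,U_+)=|\sigma_1|+|\sigma_2|.
$$

\subsection{The algorithm}
An $i$-front is a jump with
$$
r_b-r_a=\sigma\ne0,\qquad u_b-u_a=(-1)^i(\sigma+H),\qquad H\ge0.
$$
If $\sigma>0$, we call it a shock and give it the speed $\Lambda=(-1)^i\sqrt{(p_b-p_a)/(v_a-v_b)}$. If $\sigma<0$, we call it a rarefaction front and give it the speed $\Lambda=(-1)^ic_a$. Its \emph{defect} is $D=\sigma+H-S(r_a,\sigma)$, and we require
\begin{equation}\label{tol}
|D|\le\kappa(\sigma-\kappa)^+.
\end{equation}
In particular, $H=0$ whenever $\sigma\le\kappa$.

The initial data are periodic step functions with values in $\Sigma^{(\theta)}(0)\cap\{\rho>0\}$. We solve each initial jump by \eqref{riemann}, splitting rarefaction waves into fronts with $|\sigma|\le\nu$. The fronts then evolve by three rules.
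\begin{enumerate}
\item[(a)] \emph{Crossing.} Fronts of different families cross, and each keeps its jumps in $r$ and $u$.
\item[(b)] \emph{Merging.} Fronts of the same family merge into one, so that $\sigma=\sigma'+\sigma''$ and $H=H'+H''$. The front disappears if $\sigma=0$.
\item[(c)] \emph{Correction.} If an outgoing front violates \eqref{tol}, it is replaced by the solution of \eqref{riemann}, with rarefaction waves split as before.
\end{enumerate}
We call (a) and (b) interactions. As usual \cite{Bressan}, we allow arbitrarily small displacements of the fronts, so that only two fronts meet at a time and corrections are made at distinct points. Their total effect can be made smaller than any prescribed error, and we ignore it.

Two adjacent rarefaction fronts of one family move apart, so they never merge. Hence all rarefaction fronts have $|\sigma|\le\nu$. Since $\nu<\kappa$, only shocks are ever corrected. For any front, the strengths in \eqref{riemann} are $\sigma+\varepsilon$ in its own family and $\varepsilon$ in the other, where
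$$
S(r_a,\sigma+\varepsilon)+S(r_b,\varepsilon)=\sigma+H,\qquad |\varepsilon|\le|D|/2.
$$
If $\sigma>0$, then $\sigma+\varepsilon>0$. Under \eqref{tol}, $|\sigma|\le d\le2|\sigma|$. A correction does not change the sum of the quantities $d$.

Since $H\ge0$, the invariant $r+u$ does not increase from ahead to behind across a 1-front, and $r-u$ does not increase across a 2-front. Therefore the new state in (a) or (c) lies in $\Sigma^{(\theta)}(0)$, and so do the states within a rarefaction fan. Thus \eqref{region} always holds, and $|\Lambda|\le1$.

\subsection{Interaction estimates}
At an interaction of fronts with strengths $\sigma'$ and $\sigma''$, let $z=\min\{|\sigma'|,|\sigma''|\}$ if they have the same family and opposite signs, and $z=0$ otherwise. The next lemma is a form of Nishida's inequality that includes the loss by cancellation; compare \cite{AC}.

\begin{lemma}[Interaction Estimate]\label{inter}
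Suppose that the incoming states satisfy $r\ge-N$ and that $\theta\le\theta_*$. Then the sum of the quantities $d$ increases by at most
$$
K\theta|\sigma'\sigma''|-z/K.
$$
If $|\sigma'|,|\sigma''|\le2$, the term $z/K$ may be replaced by $z/C$.
\end{lemma}

\begin{proof}
We treat $\theta=0$ first and then perturb.

\smallskip
1. Let $\theta=0$. Then $S=S(\sigma)$, and $d$ depends only on the jumps in $r$ and $u$. Hence a crossing changes nothing. Call $(P,Q)\in[0,\infty)^2$ admissible for a jump if
$$
P-Q=r_--r_+,\qquad -(P+Q)\le u_--u_+\le S(P)+S(Q).
$$
The function $S(\sigma)/\sigma$ is nondecreasing for $\sigma>0$, so $S$ is superadditive there. Consequently, the sum of admissible pairs is admissible for the sum of the jumps.

The pair $P=\sigma_2^++\sigma_1^-$, $Q=\sigma_1^++\sigma_2^-$ obtained from \eqref{riemann} is admissible. It minimizes $P+Q$: if $\sigma_1\sigma_2\le0$, one of $P,Q$ vanishes, and otherwise one of the two inequalities is an equality. Thus $d=\min(P+Q)$, and $d$ is subadditive.

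\smallskip
2. Still for $\theta=0$, consider the merging of a 2-shock $\sigma'$ with a 2-rarefaction front $\sigma''$; the first family is symmetric. The shock has $u_--u_+\ge0$, and its minimal pair satisfies $P\ge\sigma'$ and $P+Q\le2\sigma'$. The rarefaction front has $r_--r_+=u_--u_+=-|\sigma''|$. Put
$$
s=\frac{z}{2\max_{[0,2\sigma']}S'}\le\frac z2.
$$
Then $S(P-s)+S(Q+|\sigma''|-s)\ge S(P)+S(Q)-|\sigma''|$ and $2s\le P$. Hence $(P-s,\,Q+|\sigma''|-s)$ is admissible for the merged jump, and the sum of the $d$ drops by at least $2s$. This proves the lemma for $\theta=0$.

\smallskip
3. Let $\theta>0$. Denote by $\mathbf s',\mathbf s''\in\R^2$ the strengths \eqref{riemann} of the two incoming jumps. The strengths of the merged jump are a function $F(\theta,r_-,\mathbf s',\mathbf s'')$ with $C^3$ norm at most $K$. The difference $F(\theta,\cdot)-F(0,\cdot)$ vanishes when $\theta=0$, when $\mathbf s'=0$, and when $\mathbf s''=0$. It is therefore bounded by $K\theta|\mathbf s'||\mathbf s''|$. Applying Steps 1--2 to the isothermal jumps with strengths $\mathbf s'$ and $\mathbf s''$ gives the result for a merging.

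In a crossing, the front $\sigma'$ keeps its jumps while its value of $r_-$ changes by $\pm\sigma''$. The resulting change of its strengths vanishes when $\theta=0$, when its jumps vanish, and when $\sigma''=0$. It is thus at most $K\theta|\sigma'\sigma''|$.
\end{proof}

Let $V(t;I)$ be the sum of $d$ over the fronts in $I$ at time $t$. It is comparable to $\TV(r(t);I)$. We use trapezoids whose sides move inward with speed $2$, so that fronts can leave but not enter.

\begin{lemma}[Bounds in a Trapezoid]\label{trap}
Let $V(t)$ be the sum of $d$ over the section at time $t$ of a trapezoid with base at time $t_1$. Suppose that $V(t_1)\le M$, that $r\ge-N$ on the base, and that $\theta\le\theta_*$. Up to time $t$, let $B$ be the sum of $d$ over the fronts that have left. Let $Z$ and $\mathcal I$ be the sums of $z$ and $|\sigma'\sigma''|$ over the interactions, and let $Z_0$ be the part of $Z$ with $|\sigma'|,|\sigma''|\le2$. Then, as long as the approximate solution is defined,
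\begin{equation}\label{trapbound}
V(t)+B+Z_0/C\le V(t_1)+1,\qquad Z+\mathcal I\le K,\qquad r\ge-N-M-1.
\end{equation}
The upward jumps of $V$ add up to at most $1$.
\end{lemma}

\begin{proof}
Let $K_1$ be the constant of Lemma \ref{inter} for the range $r\ge-N-M-1$. As long as $K_1\theta\mathcal I\le1$, that lemma gives the first inequality, the bound on $Z$, and the last assertion. The bound on $r$ follows as well, because any value of $r$ differs from its value at the left end of the base by at most $V(t)+B$.

We next bound $\mathcal I$. A correction raises the total strength of the rarefaction fronts by $\varepsilon^-$, and a merging lowers it by $z$. Hence $\sum\varepsilon^-\le V(t)+B+Z$. A correction changes the signed sum of all strengths by $2\varepsilon$, and interactions preserve this sum. Hence $2|\sum\varepsilon|\le V(t_1)+V(t)+B$. It follows that $\sum|\varepsilon|\le K$.

Let $\mathcal Q$ be the sum of $|\sigma_\alpha\sigma_{\alpha'}|$ over all pairs of fronts in the section that either have the same family or consist of a 2-front to the left of a 1-front. An interaction lowers $\mathcal Q$ by at least $|\sigma'\sigma''|$. A correction raises it by at most $C(M+1)|\varepsilon|$. Thus $\mathcal I\le K_2$, with $K_2$ depending only on $M$ and $N$.

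The next interaction adds at most $(M+1)^2$ to $\mathcal I$. If $K_1\theta_*(K_2+(M+1)^2)\le1$, the condition $K_1\theta\mathcal I\le1$ therefore persists.
\end{proof}

\begin{lemma}[Continuation]\label{cont}
Suppose that, at time $t_1$, $r\ge-N$ and $V(t_1;I)\le M$ for every unit interval $I$, and let $\theta\le\theta_*$. Then the approximate solution extends to $[t_1,t_1+1]$, where
$$
r\ge-N-5M-1,\qquad V(t;I)\le5M+1\quad\mbox{for $|I|\le1$}.
$$
On a time interval covered by finitely many such steps starting from $t=0$, the number of corrections per period is bounded independently of $\nu$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{trap} to trapezoids with bases of length $5$. This gives the stated bounds, and bounds on $Z$ and $\mathcal I$ per period that are independent of $\kappa$ and $\nu$.

By the $C^2$ bound on $S$, an interaction raises $\sum|D|$ by at most $K|\sigma'\sigma''|$. A corrected front with $\sigma\ge2\kappa$ has $|D|\ge\kappa^2$, and its defect is removed. There are thus at most $K\mathcal I/\kappa^2$ such corrections.

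A corrected front with $\sigma<2\kappa$ has $H>0$. The sum of $(3\kappa-\sigma)^+$ over the fronts with $H>0$ vanishes initially and receives no contribution from the fronts created by \eqref{riemann}. It rises by at most $z$ at a merging, and falls by at least $\kappa$ at such a correction. There are thus at most $Z/\kappa$ of these corrections.

The number of fronts per period is therefore finite. Mergings reduce this number, and two fronts cross at most once. Hence interactions cannot accumulate.
\end{proof}

From now on, $o(1)$ denotes a quantity that tends to zero when $\kappa\to0$ and $\nu\to0$ sufficiently fast in terms of $\kappa$. The data and the time interval are fixed in this limit. In particular, $\nu$ times the number of corrections is $o(1)$.

By \eqref{tol}, a shock front differs from an exact shock by at most $K\kappa|\sigma|$ in the velocity jump. A rarefaction front has $|\sigma|\le\nu$. Hence each front satisfies the Rankine--Hugoniot conditions up to $K\kappa|\sigma|$. Since exact compressive shocks dissipate every convex entropy \cite{Dafermos}, each entropy inequality also holds up to $o(1)|\sigma|$. Whenever Lemma \ref{cont} provides bounds on every bounded time interval, Helly's theorem thus gives a sequence of approximations converging in $L^1_{\rm loc}$, for every $t$, to a periodic entropy solution of \eqref{lagr}.

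\section{Space-Time Estimate of the Waves}

We first record that the Eulerian length of a portion of gas changes at a controlled rate.

\begin{lemma}[Length Estimate]\label{length}
If $|t-t'|\le1$ and $\kappa,\nu$ are small enough, then
$$
\int_{-4}^4v(t,y)\,\dd y\le C\int_{-5}^5v(t',y)\,\dd y.
$$
\end{lemma}

\begin{proof}
Let $\zeta(y)=(5-|y|)^+$. By \eqref{region}, $|u|\le\ln v\le\zeta v-\ln\zeta$ for $|y|<5$. Since $v\ge1$,
$$
\Big|\frac{\dd}{\dd t}\int\zeta v\,\dd y\Big|\le\int_{-5}^5|u|\,\dd y+o(1)\le C\int\zeta v\,\dd y.
$$
Gronwall's inequality concludes the proof.
\end{proof}

In the rest of this section and in \S 5, we consider an approximate solution on $[t_1,t_2]$, with $T=t_2-t_1\le1$, such that
\begin{equation}\label{hyp}
r\ge-N,\qquad V(t;I)\le M\ \ \mbox{for $|I|\le1$},\qquad\int_{-4}^4v(t,y)\,\dd y\le L
\end{equation}
for all $t\in[t_1,t_2]$. Note that $L\ge8$. We assume that $\theta\le\theta_*(M,N)$ and that $\kappa$ and $\nu$ are small enough. The bounds $M$ and $N$ will enter only through these smallness conditions. Fix $y_0>0$ with $y_0+4T\le3$, and put
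$$
I_j=[-y_0-jT,\,y_0+jT],\qquad V_1=V(t_1;I_4).
$$

For each front, set $\omega=|\sqrt{c_a}-\sqrt{c_b}|$. The following properties hold.
\begin{enumerate}
\item[(i)] $\rho/2\le c\le\rho$ and $\rho/2\le p\le\rho$.
\item[(ii)] $|\Lambda|\le2\sqrt{c_ac_b}$. For a shock, $\big||\Lambda|-\sqrt{c_ac_b}\big|\le K\theta|\sigma|$.
\item[(iii)] $C^{-1}|\sigma|(c_ac_b)^{1/4}\le\omega\le C|\sigma|$.
\item[(iv)] An exact shock with $\sigma\ge1$ dissipates mechanical energy at a rate at least $c_b/C$.
\end{enumerate}
Indeed, for $\theta=0$ we have $c=p=\rho$ and $\omega=2\sinh(|\sigma|/4)(c_ac_b)^{1/4}$. A shock has $|\Lambda|=\sqrt{c_ac_b}$ and dissipation rate $c_be^{-\sigma/2}(\sinh\sigma-\sigma)$. The case $\theta\le\theta_*$ follows from smooth dependence on $\theta$ in the compact range $-N\le r\le0$. In (ii), we also use that the difference vanishes at $\sigma=0$.

\begin{proposition}[Space-Time Estimate]\label{spacetime}
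Let $y_\alpha(t)$ be the positions of the fronts. Under \eqref{hyp},
$$
\int_{t_1}^{t_2}\sum_{y_\alpha(t)\in I_1}\omega_\alpha\,\dd t\le CL\,(1+V_1)^{1/2}.
$$
\end{proposition}

\begin{proof}
By symmetry, it suffices to treat the 2-fronts. Let $\Delta$ be the trapezoid with base $\{t_1\}\times I_4$ and top $\{t_2\}\times I_2$. Set $\tau=(1+V_1)^{-1/2}$. The proof has four steps.

\smallskip
1. \emph{Weighted lengths.} Let $g=c^{-1/2}$. By (i), $\int_{-4}^4g\,\dd y\le CL$. Consider $G=\int g\,\dd y$ over the interval between two curves with speeds $\Lambda_-$ and $\Lambda_+$. The derivative $G'$ is the sum of $(c-\Lambda_-)g$ at the left end, $(\Lambda_+-c)g$ at the right end, and the jumps of $(c-\Lambda)g$ across the fronts in between.

The jump across a 1-front has absolute value
\begin{equation}\label{transversal}
\omega\,\Big|1-\frac{|\Lambda|}{\sqrt{c_ac_b}}\Big|\le K(\theta+\nu)|\sigma|.
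\end{equation}
A 2-front contributes $j_b=(\Lambda-c_b)g_b$ to the interval behind it, and $j_a=(c_a-\Lambda)g_a$ to the interval ahead of it. By (ii) and the choice of speeds,
\begin{equation}\label{j}
\begin{aligned}
&|j_a+\omega|+|j_b+\omega|\le K\theta|\sigma|&&\mbox{for a shock},\\
&j_a=0,\quad 2\omega\le j_b\le3\omega&&\mbox{for a rarefaction front}.
\end{aligned}
\end{equation}
The sides of $\Delta$ give negative contributions. Summed over all fronts in $[-4,4]$, the errors in \eqref{transversal}--\eqref{j} are at most $KM(\theta+\nu)\le1$.

\smallskip
2. \emph{Weak shocks.} The 2-fronts divide each section of $\Delta$ into gaps. Assign to each front $\alpha$ the gap behind it, and let $G_\alpha$ be the weighted length of that gap. Let $G_*$ be the weighted length of the remaining gap at the right end. Define
$$
k(\sigma)=\begin{cases}|\sigma|&\mbox{for $-\nu\le\sigma\le0$},\\ \min\{(\sigma-1)^+,\nu\}&\mbox{for $\sigma>0$},\end{cases}
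$$
and
$$
\mathcal U(t)=G_*+\sum_\alpha\big(G_\alpha-\tau k(\sigma_\alpha)\big)^+.
$$
Then $0\le\mathcal U\le CL$.

Between events, a shock with $\sigma\le1$ has $k=0$, so its gap contributes $-\omega$ to $\mathcal U'$, up to the errors of Step 1. Apart from those errors, a gap can grow only if its front $\alpha$ is a rarefaction front. This growth affects $\mathcal U$ only when $G_\alpha\ge\tau|\sigma_\alpha|$, and its rate is then at most $3\omega_\alpha\le CG_\alpha/\tau$. Hence
\begin{equation}\label{Uprime}
\mathcal U'\le-\sum_{0<\sigma_\alpha\le1}\omega_\alpha+\frac{CL}{\tau}.
\end{equation}

We now bound the upward jumps of $\mathcal U$. Crossings and mergings of 1-fronts cause none, and neither do exits through the left side.

When a 2-front $\sigma'$ merges with the 2-front $\sigma''$ ahead of it, the gap between them has vanished. Thus $\mathcal U$ rises by at most $\tau(k(\sigma')-k(\sigma'+\sigma''))^+$. This is zero for two shocks, because $k$ is nondecreasing on $[0,\infty)$. It is also zero if one front is a shock of strength greater than $2$, because then $k(\sigma'+\sigma'')=\nu=\max k$. In the remaining cases, it is at most $\tau z$. If the merged front disappears, joining the two adjacent gaps causes no further increase.

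When a front exits through the right side, $\mathcal U$ rises by at most $\tau k(\sigma)\le\tau d$. A correction changes the strength of one front and splits one gap, so it raises $\mathcal U$ by at most $C\tau\nu$.

By \eqref{trapbound}, all the upward jumps add up to at most
$$
\tau(Z_0+B)+o(1)\le C\tau(1+V_1).
$$
Integrating \eqref{Uprime}, we obtain
\begin{equation}\label{weak}
\int_{t_1}^{t_2}\sum_{0<\sigma_\alpha\le1}\omega_\alpha\,\dd t\le\frac{CL}{\tau}+C\tau(1+V_1),
\end{equation}
where the sum is over the 2-fronts in $\Delta$.

\smallskip
3. \emph{Strong shocks.} By \eqref{region}, the energy $e=\frac12u^2+\int_1^\rho p(s)s^{-2}\,\dd s$ and its flux $up$ satisfy $|e|\le Cv$ and $|up|\le1$. Test the energy balance with a cut-off function equal to $1$ on $[-3,3]$ and supported in $[-4,4]$. By (iv),
$$
\int_{t_1}^{t_2}\sum_{\sigma_\alpha>1,\ |y_\alpha|\le3}c_{b,\alpha}\,\dd t\le CL.
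$$
Each section of $\Delta$ contains at most $1+V_1$ shocks with $\sigma>1$, and $\omega\le\sqrt{c_b}\le\tau+c_b/\tau$. Hence \eqref{weak} also holds for these shocks.

\smallskip
4. \emph{Rarefaction fronts.} Let $0\le\zeta\le1$ equal $1$ on $I_1$ and vanish outside $I_2$, with $|\zeta'|\le1/T$. By Step 1,
$$
\frac{\dd}{\dd t}\int\zeta g\,\dd y\ge\int\zeta'\sqrt c\,\dd y+2\sum_{\sigma_\alpha<0}\zeta(y_\alpha)\omega_\alpha-2\sum_{\sigma_\alpha>0}\zeta(y_\alpha)\omega_\alpha-1,
$$
with sums over the 2-fronts. The first term on the right is at least $-2$. After integration in time, the contribution of the rarefaction fronts in $I_1$ is bounded by $CL$ plus that of the shocks in $I_2$. Steps 2--3 and the choice of $\tau$ complete the proof.
\end{proof}

\section{Lower Bound of the Averaged Pressure and Decay of the Variation}

Proposition \ref{spacetime} gives little weight to the waves near the vacuum. We now show that no wave can stay there for the whole time interval. Define the Lipschitz function
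$$
\varphi(t,y)=\int_{-4}^yu(t,y')\,\dd y'-\int_{t_1}^tp(t',-4)\,\dd t'.
$$
Then $\partial_y\varphi=u$, and $\partial_t\varphi=-p+o(1)$ uniformly on $[t_1,t_2]\times[-4,4]$. Since $r\ge-N$, for small $\kappa$ we have
\begin{equation}\label{phit}
\rho/4\le-\partial_t\varphi\le2\rho.
\end{equation}
Let $\varphi_1(y)$ and $\varphi_2(y)$ be the averages of $\varphi(\cdot,y)$ over the first and second halves of $[t_1,t_2]$. Their difference $\Pi=\varphi_1-\varphi_2$ is, up to $o(1)$, a weighted time integral of the pressure on the particle $y$.

\begin{lemma}[Harnack-Type Inequality]\label{harnack}
Under \eqref{hyp}, $|\varphi_1'|,|\varphi_2'|\le4L/T$ on $[-4,4]$, and
$$
\Pi(y)\ge\Pi_0:=\exp(-128L^2/T^2)\qquad\mbox{for $|y|\le3$}.
$$
\end{lemma}

\begin{proof}
For $t',t''\in[t_1,t_2]$ and $y,y'\in[-4,4]$, the first equation in \eqref{lagr} gives
$$
\Big|\int_{t'}^{t''}\big(u(t,y)-u(t,y')\big)\,\dd t\Big|
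=\Big|\int_{y'}^y\big(v(t'',\cdot)-v(t',\cdot)\big)\Big|+o(1)\le L+o(1).
$$
Averaging over $y'$ and using $|u|\le v$, we find $|\int_{t'}^{t''}u(t,y)\,\dd t|\le2L$. This bounds $\varphi_1'$ and $\varphi_2'$.

The function $\Pi$ is the integral of $-\partial_t\varphi$ against the tent function of height $1$ on $[t_1,t_2]$. Let $J$ be the middle half of this interval. By \eqref{phit} and the Cauchy--Schwarz inequality,
$$
\Pi(y)\ge\frac18\int_J\rho\,\dd t\ge\frac{T^2}{32}\Big(\int_Jv\,\dd t\Big)^{-1}.
$$
Hence $\int_{-4}^4\Pi^{-1}\,\dd y\le16L/T$. Since $|\Pi'|\le8L/T$, for $|y|\le3$ we have
$$
\frac{16L}{T}\ge\int_0^1\frac{\dd s}{\Pi(y)+8Ls/T}=\frac{T}{8L}\ln\Big(1+\frac{8L}{T\,\Pi(y)}\Big).
$$
The lower bound follows.
\end{proof}

\begin{proposition}[Decay Inequality]\label{decay}
Under \eqref{hyp},
\begin{equation}\label{key}
1+V(t_2;I_0)\le\exp(CL^2/T^2)\,\big(1+V(t_1;I_4)\big)^{1/2}.
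\end{equation}
\end{proposition}

\begin{proof}
Let $0\le\zeta\le1$ equal $1$ on $I_0$ and vanish outside $I_1$, with $|\zeta'|\le1/T$. Set
$$
\chi(t,y)=\zeta(y)\,\min\Big\{1,\frac{(\varphi_1(y)-\varphi(t,y))^+}{\Pi_0}\Big\}.
$$
Since $\varphi$ decreases in $t$, we have $\varphi(t_1,\cdot)\ge\varphi_1$ and $\varphi(t_2,\cdot)\le\varphi_2$. By Lemma \ref{harnack},
\begin{equation}\label{ends}
\chi(t_1,\cdot)=0,\qquad\chi(t_2,\cdot)=\zeta.
\end{equation}

The function $\varphi$ is continuous, so its derivative along a front may be computed on either side. We use the side of lower density $\underline\rho$. By \eqref{region}, \eqref{phit}, and (i)--(ii),
$$
\Big|\frac{\dd\varphi}{\dd t}\Big|\le2\underline\rho+|\Lambda|\,|\ln\underline\rho|\le C(c_ac_b)^{1/4}.
$$
Here we used that $\underline\rho^{1/4}|\ln\underline\rho|$ is bounded. Also $|\Lambda|\le2(c_ac_b)^{1/4}$. Together with (iii) and $d\le2|\sigma|$, these bounds give
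$$
d_\alpha\Big|\frac{\dd}{\dd t}\chi(t,y_\alpha(t))\Big|\le\frac{CL}{T\,\Pi_0}\,\omega_\alpha.
$$

Now consider $\sum_\alpha d_\alpha\chi(t,y_\alpha(t))$. Since $\chi$ is continuous and $0\le\chi\le1$, Lemma \ref{trap} shows that the upward jumps of this sum add up to at most $1$. In view of \eqref{ends},
$$
V(t_2;I_0)\le1+\frac{CL}{T\,\Pi_0}\int_{t_1}^{t_2}\sum_{y_\alpha\in I_1}\omega_\alpha\,\dd t.
$$
Proposition \ref{spacetime} now yields \eqref{key}.
\end{proof}

\section{Proof of the Main Theorems}

The construction is invariant under translations in $y$ and under $(t,y)\mapsto(t,y)/\lambda$. We may thus apply the preceding results around any point and with any unit of length $\lambda$.

\begin{proof}[Proof of Theorem \ref{main1}]
We first prove the estimate for step data and then pass to general data.

\smallskip
1. Let $\theta=0$, and let the data be a periodic step function without vacuum. By Lemma \ref{cont}, the approximations exist for all times. On each bounded time interval, they satisfy the first two bounds in \eqref{hyp} for some $M$ and $N$ depending on the data. A sequence of them converges to an entropy solution. We claim that, if $t\ge1$ and $\int_{-5}^5v(t,y)\,\dd y\le X$, then this solution satisfies
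\begin{equation}\label{local}
\|\ln\rho(t)\|_{L^\infty(-1,1)}+\TV\big((\ln\rho,u)(t);(-1,1)\big)\le\exp(CX^2).
\end{equation}

By Lemma \ref{length}, the approximations satisfy \eqref{hyp} on $[t-1,t]$ with $L=CX$. Set
$$
T_k=\frac1{8k^2},\qquad s_k=\sum_{j=1}^kT_j<\frac14,\qquad W_k=1+V\big(t-s_k;[-1-4s_k,1+4s_k]\big).
$$
Proposition \ref{decay} gives $W_{k-1}\le\exp(CL^2k^4)\,W_k^{1/2}$. Hence, for every $n$,
$$
\ln W_0\le CL^2\sum_{k=1}^\infty2^{-k}k^4+2^{-n}\ln(1+4M).
$$
We choose $n$ so that the last term is at most $1$, and then take $\kappa$ and $\nu$ small enough for these finitely many steps. This gives $V(t;[-1,1])\le\exp(CX^2)$.

Some point of $[-1,1]$ has $v\le L$, so $|u|\le|\ln\rho|\le\ln L+V(t;[-1,1])$ on this interval. Moreover, $u$ increases in $y$ only across rarefaction fronts, and there by $|\sigma|$. Thus $\TV(u)\le2V+2\sup|u|$ on $[-1,1]$. Lower semicontinuity proves \eqref{local}.

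\smallskip
2. Return to Eulerian coordinates and assume \eqref{mass}. Let $y_j$ be the mass coordinate of $x_j$ at time $t$, and take $\lambda=\mu/5\le t$ as the unit. For each $y\in[y_2,y_3]$, the interval $[y-5\lambda,y+5\lambda]$ lies in $[y_1,y_4]$. Therefore \eqref{local} applies around $y$ with $X=(x_4-x_1)/\lambda$. Since $\rho\le1$, we have $y_3-y_2\le x_4-x_1$, so at most $X+1$ such intervals are needed to cover $[y_2,y_3]$. This proves \eqref{universal} for step data.

\smallskip
3. Approximate general data in $L^1_{\rm loc}$ by periodic step functions with values in $\Sigma^{(0)}(0)\cap\{\rho>0\}$. If the data are periodic, keep their period; otherwise let the periods tend to infinity. Let $(\rho^n,m^n)$ be the corresponding solutions.

Fix $t>0$, $R>0$, and $0<\mu\le t$. Remove from $[-R,R]$ the two end pieces that carry mass $\mu$ each at time $t$, or the whole interval if its mass is at most $2\mu$. Since $|m^n|\le C\sqrt{\rho^n}$, the $L^1$ norm of $(\rho^n,m^n)(t)$ on the removed set is at most $C\sqrt{R\mu}$. On the remaining interval, \eqref{universal} bounds its variation uniformly in $n$. As $\mu$ is arbitrary, $(\rho^n,m^n)(t)$ is precompact in $L^1_{\rm loc}(\R)$.

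The equations make the sequence weakly equicontinuous in $t$. Hence a subsequence converges in $L^1_{\rm loc}(\R)$ for every $t$. The entropy pairs in Definition \ref{def} are continuous on the compact set $\Sigma^{(0)}(0)$, so the limit is an entropy solution. If it satisfies \eqref{mass}, then the solutions $(\rho^n,m^n)$ satisfy \eqref{mass} with $\mu/2$ for large $n$. Lower semicontinuity gives \eqref{universal} with a larger absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Here we argue by induction over dyadic time intervals.

\smallskip
1. For small $\theta$, \eqref{amplitude} implies $|u_0|+r(\rho_0)\le3A$. After the scaling \eqref{scaling}, the data lie in $\Sigma^{(\theta)}(0)$ and satisfy $v_0\le e^{4A}$. Suppose first that they form a periodic step function. Let $L=Ce^{4A}$ be the bound that Lemma \ref{length} gives when $t'=0$.

Choose $M_0$, depending only on $A$, so large that every initial Riemann solution has $d\le M_0$ and $r\ge-M_0$, and that
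\begin{equation}\label{M0}
\exp(4CL^2)\,(1+6M_0)^{1/2}\le M_0,
\end{equation}
where $C$ is the constant in \eqref{key}. Put $N_0=M_0+\ln L$. Choose $\theta_A$ so small that Lemma \ref{cont} applies with $(M_0,N_0)$, and that Proposition \ref{decay} applies with
$$
M=5M_0+1,\qquad N=N_0+5M_0+1.
$$

\smallskip
2. Let $s_0>0$ be so small that, up to time $s_0$, the waves issuing from distinct initial jumps stay more than $2s_0$ apart. Put $s_k=2^ks_0$. We claim that, for each $k$ and for $\kappa,\nu$ small enough, the approximate solution exists up to time $s_k$ and satisfies
\begin{equation}\label{induction}
r(s_k,\cdot)\ge-N_0,\qquad V(s_k;I)\le M_0\quad\mbox{for $|I|\le2s_k$}.
\end{equation}
This holds for $k=0$. Assume it for $k$, and take $s_{k+1}$ as the unit. By Lemmas \ref{cont} and \ref{length}, the solution extends to $[\frac12,1]$ and satisfies \eqref{hyp} there, around every point, with the above $M$, $N$, and $L$.

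Apply Proposition \ref{decay} with $T=\frac12$ and $y_0=1$, so that $I_4=[-3,3]$. By \eqref{M0}, $V(1;[-1,1])\le M_0$. Some point of $[-1,1]$ has $r\ge-\ln L$, and hence $r\ge-N_0$ on this interval. This is \eqref{induction} for $k+1$.

\smallskip
3. The argument also shows that $r\ge-N$ and $V(t;I)\le M$ for $|I|\le t$, at all intermediate times $t$. Passing to the limit and returning to Eulerian coordinates, we obtain an entropy solution satisfying \eqref{GLbound}, with $C_A$ independent of the step function and of $\theta$.

These bounds give compactness in $L^1_{\rm loc}(\R)$ for each $t>0$. General data are therefore reached by approximation, as in Step 3 of the previous proof.

The same compactness applies as $\theta\to0$. The limit is a weak solution of the isothermal equations that satisfies \eqref{GLbound} and the energy inequality with the given initial data. By the energy inequality, it attains the data strongly, and all its jumps are compressive shocks. Since it is locally $BV$ for $t>0$, the production of any smooth entropy is concentrated on these shocks \cite{Dafermos}. All the inequalities in Definition \ref{def} follow.
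\end{proof}

\section{Vacuum States and Periodic Solutions}

The disappearance of vacuum found in \cite{CHW} for Riemann solutions has the following counterpart for general data.

\begin{proposition}\label{vacuum}
Let $(\rho,m)$ be a solution given by Theorem {\rm\ref{main1}}.
\begin{enumerate}
\item[(i)] For every $t>0$, $\rho(t,\cdot)$ vanishes outside an open interval, and $\ln\rho(t,\cdot)$ and $u(t,\cdot)$ are locally of bounded variation inside it. This interval is $\R$ if both half-lines have infinite initial mass.
\item[(ii)] Suppose that every interval of length $\ell$ has initial mass at least $\delta\ell$. Then there is $C_\delta$ such that, for all $t\ge\ell$ and all intervals $I$,
$$
\rho(t,\cdot)\ge\frac1{C_\delta},\qquad\TV\big((\rho,u)(t);I\big)\le C_\delta\Big(1+\frac{|I|}{t}\Big).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the interior of the convex hull of the support of $\rho(t,\cdot)$. Every compact subinterval has positive mass on both sides, so \eqref{universal} applies to it with a small $\mu$. Since $|m|\le\rho|\ln\rho|\le1$, the mass of any interval changes by at most $2t$ in time $t$. This proves (i).

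In (ii), $\delta\le1$. For $t\ge\ell$, an interval of length $6t/\delta$ has initial mass at least $3t$, and hence mass at least $t$ at time $t$. We apply \eqref{universal} with $\mu=t$ and $x_4-x_1=(1+12/\delta)t$ to intervals of length $t$, and sum.
\end{proof}

For large periodic data, we obtain the decay rate of Glimm-Lax \cite{GL}.

\begin{proposition}\label{periodic}
Let the data have period $\ell$ and mean $(\bar\rho,\bar m)$ with $\bar\rho>0$. Let $(\rho,m)$ be a periodic solution given by Theorem {\rm\ref{main1}} or Theorem {\rm\ref{main2}}. Then
$$
\big\|(\rho,m)(t)-(\bar\rho,\bar m)\big\|_{L^\infty}+\TV\big((\rho,m)(t);[0,\ell]\big)\le\frac{C'\ell}{t}\qquad\mbox{for $t\ge\ell$},
$$
where $C'$ depends only on $\bar\rho$ in the first case and only on $A$ in the second.
\end{proposition}

\begin{proof}
By Proposition \ref{vacuum}(ii) or \eqref{GLbound}, the variation over $\lfloor t/\ell\rfloor$ periods is bounded independently of $t$ and $\ell$. Divide by the number of periods, and use the conservation of the mean.
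\end{proof}

\begin{remark}\label{example}
For $\theta=0$ and $0\le t<1$, the functions
$$
\rho=e^{-\xi},\qquad u=-\xi,\qquad\xi=\Big(1+\frac{x}{1-t}\Big)^+,
$$
form a locally Lipschitz solution with values in $\Sigma^{(0)}(0)$. It is the time reversal of a rarefaction wave expanding into the vacuum. As $t\to1$, the density tends to the characteristic function of $\{x<0\}$, and $\TV(\ln\rho(t);(-1,1))\to\infty$. Thus an exterior vacuum can form at a positive time, and mass on one side alone does not control the variation, even for solutions without shocks.
\end{remark}

\end{document}
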